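\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\s}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\dth}{\partial_\theta}
\newcommand{\eqdefa}{\overset{\rm def}{=}}
\newcommand{\andf}{\quad\hbox{and}\quad}
\newcommand{\with}{\quad\hbox{with}\quad}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\newtheorem{defi}{Definition}[section]
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
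\numberwithin{equation}{section}

\begin{document}

\title[Generic large data for the Navier-Stokes equations]{Density and genericity
results for large global solutions of the Navier-Stokes equations in~$\T^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
J.-Y. Chemin and I. Gallagher found in~\cite{cgens,cg} special families of arbitrarily
large initial data for which the three dimensional incompressible Navier-Stokes equations
have a global smooth solution. We prove that, on the torus, such data exist near every
profile: as the viscosity goes to zero they become dense in the Besov spaces of any
negative regularity, in particular in the scale invariant
spaces~$B^{-1+\frac3p}_{p,q}$ with~$3<p<\infty$ and~$q<\infty$. It follows that for
a Baire generic~$U$ in one of the latter spaces, the unique solution with
data~$\lam U$ is global and smooth for arbitrarily large values of~$\lam$. We also
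show that a single generic~$U$ has every smooth mean free solution of the Euler equations
among its vanishing viscosity limits. The proof relies on an initial layer, constructed
with exponential accuracy, in which one oscillating wave takes any given
flow to any other.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{On the set of data generating a global solution}
This paper deals with the incompressible Navier-Stokes system with viscosity~$\nu>0$
on the torus~$\T^3=(\R/2\pi\Z)^3$,
\[
(NS_\nu)\ \left\{
\begin{array}{c}
\partial_t u+u\cdot\nabla u-\nu\Delta u=-\nabla P\\
\dive u=0\\
u_{|t=0}=u_0.
\end{array}\right.
\]
There is no external force, and all initial data are real valued and mean free. Small
viscosity and large data are the same thing: if~$\lam=1/\nu$, then~$u$
solves~$(NS_\nu)$ with data~$u_0$ if and only if~$\lam u(\lam t,x)$ solves~$(NS_1)$
with data~$\lam u_0$.

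Data which are small with respect to~$\nu$ in a suitable scale invariant norm generate a
global smooth solution. This was proved by H. Fujita and T. Kato~\cite{fk}
in~$H^{\frac12}$, by T. Kato~\cite{kato} in~$L^3$, by M. Cannone, Y. Meyer and
F. Planchon~\cite{cmp} in~$B^{-1+\frac3p}_{p,\infty}$ for finite~$p$, and by H. Koch and
D. Tataru~\cite{kt} in~$BMO^{-1}$. For large data the question is open. Singular
solutions have recently been constructed in the presence of a smooth force
(see~\cite{openai,leiren}), which gives a further reason to ask how large the set of data
generating a global solution really is.

That set is open, by results of I. Gallagher, D. Iftimie and F. Planchon~\cite{gip} and
of P. Auscher, S. Dubois and P. Tchamitchian~\cite{adt}. J.-Y. Chemin and I. Gallagher
showed in~\cite{cgens,cg} that it contains the data satisfying a nonlinear smallness
condition. In~\cite{cg} this condition asks that the nonlinear term, computed on the heat flow of~$u_0$,
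be exponentially small with respect to a norm of~$u_0$, and it holds for some
oscillating data which are large in every scale invariant space. Many other large
examples are now known, among them data varying slowly in one
direction~\cite{cgslow,cgp}, sums of such data with data already known to generate a
global solution~\cite{cgz,bcg}, and data close to Beltrami fields~\cite{llz}. All of
them have a particular shape, and these results give no information on the neighbourhood
of~$\lam U$ when~$U$ is an arbitrary vector field and~$\lam$ is large. Genericity of
regular solutions is known with respect to the force, since A. Fursikov~\cite{fursikov}.
We are not aware of any result of that kind with respect to the initial data, in a space
where the equations are wellposed.

Another line of research uses high frequency oscillations to act on the low frequencies.
It begins with the norm inflation result of J. Bourgain and N. Pavlovi\'c~\cite{bp}, and
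includes the non uniqueness theorem of M. Coiculescu and S. Palasek~\cite{cp}. The works
closest to ours are that of S. Palasek~\cite{palasek}, where smooth data bounded
in~$BMO^{-1}$ produce an arbitrarily large growth, and that of Z. Chen, S. Liu and
Z. Yin~\cite{cly}, where data with two smooth solutions are shown to be dense
in~$B^{-1}_{\infty,q}$ for~$2<q<\infty$. In these works the oscillation is measured in a
space with~$p=\infty$, so its frequency can be increased at no cost. Global smooth
solutions for data of infinite energy are also studied by A. Cheskidov and
H. Hou~\cite{ch}. We stress that we shall only deal with the unique solution given by
the classical local theory, in spaces where it depends continuously on the data.

Our purpose is to show that at high Reynolds number, data generating a global solution
are found near every profile, in all the spaces~$B^{-1+\frac3p}_{p,q}$ with~$p>3$
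and~$q<\infty$. From this we deduce a global existence theorem for generic large data,
and a description of their inviscid limits.

\subsection{Definitions}
We denote by~$\PP$ the Leray projector and by~$(\Delta_j)_{j\geq0}$ a Littlewood-Paley
decomposition on~$\T^3$, so that
\[
\|f\|_{B^{-s}_{p,q}}\eqdefa\bigl\|\bigl(2^{-js}\|\Delta_jf\|_{L^p}\bigr)_j\bigr\|_{\ell^q}.
\]
A \emph{trigonometric field} is a real, mean free, divergence free vector field on~$\T^3$
with finitely many nonzero Fourier coefficients.

\begin{defi}\label{admissible}
{\sl We call admissible the space~$X$ of real, mean free, divergence free vector fields
in~$B^{-s}_{p,q}(\T^3)$ when
\[
0<s<1,\qquad r\eqdefa\frac3{1-s}\leq p\leq\infty\andf 1\leq q<\infty.
\]}
\end{defi}

The case~$p=r$ gives the scale invariant spaces~$B^{-1+\frac3p}_{p,q}$
with~$3<p<\infty$. The case~$p=\infty$ gives spaces of almost bounded vector fields
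when~$s$ is small. Trigonometric fields are dense in~$X$, and~$X$ is embedded
in~$B^{-1+\frac3r}_{r,q}$.

We shall use two classical facts (see~\cite{fk,kato,cmp} and~\cite[Chapter 5]{bcd}; the
proofs are the same in the periodic case). First, for~$u_0$ in~$X$, the integral form
of~$(NS_\nu)$ has a unique maximal solution such that
\begin{equation}\label{katoclass}
u\in C(]0,T^\star[\,;L^r)\andf\lim_{t\to0}t^{\frac s2}\|u(t)\|_{L^r}=0.
\end{equation}
We call it \emph{the} solution. It is smooth for~$t>0$, and it is the classical solution
if~$u_0$ is smooth. We write~$\cG_\nu$ for the set of data in~$X$ such
that~$T^\star=\infty$. Second, there is an absolute constant~$c_0>0$ such that
\begin{equation}\label{small}
\|u(t)\|_{H^{\frac12}}\leq c_0\nu\ \hbox{ for some }t<T^\star
\quad\Longrightarrow\quad T^\star=\infty.
\end{equation}

\subsection{Statement of the results}
\subsubsection{Global existence results}
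The first theorem says that a high frequency perturbation of logarithmic amplitude can
turn any flow into any other in a very short time.

\begin{theo}\label{steering}
{\sl Let~$U$ and~$V$ be trigonometric fields. There is a constant~$C$ such that for
all small enough~$\nu$, one can find a trigonometric field~$u_{0,\nu}$, a
number~$N\geq\nu^{-\frac12}$ and a time~$t_\nu$ in~$]0,|\log\nu|^{-1}]$ with the
following properties. The spectrum of~$u_{0,\nu}-U$ lies in the
ring~$\{N/2\leq|\xi|\leq2N\}$ and
\begin{equation}\label{amplitude}
\|u_{0,\nu}-U\|_{L^\infty}\leq C|\log\nu|^{32}.
\end{equation}
The solution~$u_\nu$ of~$(NS_\nu)$ with data~$u_{0,\nu}$ is smooth on~$[0,t_\nu]$, and
for every positive integer~$m$,
\begin{equation}\label{target}
\|u_\nu(t_\nu)-V\|_{H^m}=O(\nu^m)\quad\hbox{as }\nu\to0.
\end{equation}
In particular if~$V=0$ and~$\nu$ is small enough, then~$u_\nu$ is global and smooth.}
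\end{theo}

\noindent{\bf Remarks}
\begin{itemize}
\item The data~$u_{0,\nu}$ converge to~$U$ in every space of negative regularity. This
cannot be improved to~$L^2$ when~$V\neq U$. Indeed if~$u_{0,\nu}$ tends to~$U$ in~$L^2$,
an energy estimate on~$u_\nu-U$ shows that so does~$u_\nu(t_\nu)$.

\item Let us explain the difficulty, in the units of~$(NS_1)$. To cancel a flow of
size~$\lam$ by its Reynolds stress, a wave of frequency~$N$ needs an amplitude of
order~$\lam^{\frac12}N$, hence a norm of order~$\lam^{\frac12}N^{\frac3p}$
in~$B^{-1+\frac3p}_{p,q}$. If that is to be small compared with~$\lam$ for every~$p>3$,
then~$N$ can hardly exceed~$\lam^{\frac12}$. Such a wave is displaced by many wavelengths
before it dies, and the stability estimates around it lose a factor which is exponential
in~$\lam^{\frac12}$. As in~\cite{cg}, we therefore need an exponentially small error,
but the heat flow is now far from providing one.
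\end{itemize}

Choosing~$V=0$ leads to the following density result.

\begin{theo}\label{density}
{\sl Let~$s>0$, $1\leq p\leq\infty$ and~$1\leq q<\infty$, and let~$U$ be any mean free,
divergence free vector field in~$B^{-s}_{p,q}$. There are trigonometric
fields~$u_{0,\nu}$, each generating a global smooth solution of~$(NS_\nu)$, such that
\[
\lim_{\nu\to0}\|u_{0,\nu}-U\|_{B^{-s}_{p,q}}=0.
\]
If~$U$ is a trigonometric field, this norm is~$O(\nu^{\frac s2}|\log\nu|^{32})$.}
\end{theo}

\noindent{\bf Remark} At fixed viscosity, this means that the distance from~$\lam U$
to~$\cG_1$ in an admissible space~$X$ is~$o(\lam)$ for every~$U$ in~$X$. For a
trigonometric field~$U$, for~$3<p<\infty$ and for large~$\lam$ we get
\[
\dist_{B^{-1+\frac3p}_{p,1}}(\lam U,\cG_1)\leq C\lam^{\frac12+\frac3{2p}}(\log\lam)^{32}.
\]
If~$U\neq0$, the data so obtained have a norm of order~$\lam$ in~$B^{-1}_{\infty,\infty}$, so they are
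large in the sense of~\cite{cg}.

\subsubsection{Genericity results}
In Theorems~\ref{steering} and~\ref{density} the data depend on the viscosity. In the
next two statements they do not. Recall that a set is residual if it contains a countable
intersection of dense open sets.

\begin{theo}\label{generic}
{\sl Let~$X$ be an admissible space and let~$(\lam_i)$ be any sequence of positive numbers
going to infinity. For all~$U$ in a residual subset of~$X$, there are infinitely many
indices~$i$ such that the solution of~$(NS_1)$ with data~$\lam_iU$ is global, and smooth
on~$]0,\infty[\,\times\T^3$.}
\end{theo}

The last theorem shows that for generic data, the inviscid limit keeps no memory of the
data.

\begin{theo}\label{inviscid}
{\sl Let~$X$ be an admissible space and let~$(\nu_i)$ be any sequence of positive numbers
going to zero. All~$U$ in a residual subset of~$X$ have the following property. For
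every~$T>0$ and every smooth, mean free solution~$u_E$ of the incompressible Euler equations
on~$[0,T]\times\T^3$, there is a subsequence of~$(\nu_i)$ along which the solution
of~$(NS_{\nu_i})$ with data~$U$ exists on~$[0,T]$ and converges to~$u_E$
in~$C([t_0,T];H^m)$, for all~$t_0$ in~$]0,T[$ and all~$m$.}
\end{theo}

\noindent{\bf Remarks}
\begin{itemize}
\item By Theorem~\ref{generic}, no condition on~$U$ which defines a nonempty open subset
of~$X$ can imply that~$\lam U$ blows up for all large~$\lam$.

\item These results do not solve the regularity problem. We do not prove that~$\cG_\nu$
is dense for a fixed~$\nu$, nor that a generic~$U$ gives a global solution for all
large~$\lam$. A generic element of~$X$ is not smooth, and the method reaches
neither~$L^3$ nor~$H^{\frac12}$.

\item Periodicity is used twice, in Section~\ref{proofchoice}: the frequencies are
discrete, and constant stresses are available. The case of~$\R^3$ is not treated.
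\end{itemize}

Theorem~\ref{steering} is proved in Section~\ref{proof1}, and the three other theorems
are deduced from it in Section~\ref{proof2}. Several ingredients come from earlier works.
Prescribing a Reynolds stress through the amplitude of a wave is the basic step of convex
integration~\cite{dls}, and it is applied to viscously decaying waves
in~\cite{cp,palasek}. Expansions with an unknown phase carried by the mean flow appear
in~\cite{mpp,cheverry}. Analytic norms with a decreasing radius are used for the
Navier-Stokes equations in~\cite{chemin,cgp}, and the idea of overcoming an exponential
instability by an analytic WKB construction is found in~\cite{gerard}. What we add is a
construction in which a single wave, of Diophantine direction, controls the whole mean
flow up to an error smaller than any power of the viscosity.

\section{Proof of Theorem~\ref{steering}}\label{proof1}

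\subsection{Main steps of the proof}
Throughout this section~$\nu$ is small, and the constants~$c$ and~$C$ do not depend on~$\nu$. Let us set
\[
L\eqdefa(\log\nu)^2,\qquad\ka\eqdefa L^{-8}\andf
\omega\eqdefa(1,2^{\frac13},2^{\frac23}).
\]
We choose~$K$ in~$\Z^3$ at distance at most one
from~$\ka^{-2}\nu^{-\frac12}\omega/|\omega|$, and we define
\[
N\eqdefa|K|,\qquad n\eqdefa\frac KN\andf\mu\eqdefa\frac1{N\sqrt\nu}\cdotp
\]
Then
\begin{equation}\label{sizes}
\frac{\ka^2}2\leq\mu\leq2\ka^2\andf\nu^{-\frac12}\leq\ka N\leq N\leq\nu^{-1}.
\end{equation}
Writing~$u(t,x)=\mu^{-1}y(\mu^{-2}t,x)$ turns~$(NS_\nu)$ into
\begin{equation}\label{rescaled}
\partial_\tau y+\mu\PP(y\cdot\nabla y)-N^{-2}\Delta y=0,\qquad\dive y=0,
\end{equation}
which we shall solve for~$\tau$ in~$[0,L]$.

A \emph{profile} is a real function~$f(x,\theta)$ on~$\T^3\times\T$, possibly depending
on~$\tau$, with values in scalars, vectors or matrices. Its Fourier coefficients are
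denoted by~$\wh f(\xi,k)$, its mean value in~$\theta$ by~$\ov f$, and~$\wt f\eqdefa f-\ov f$.
We say that~$f$ is oscillating if~$\ov f=0$. In that case~$\dth^{-1}f$ is its oscillating
primitive. The operators~$\nabla$, $\dive$ and~$\Delta$ act on~$x$ only. We denote
by~$\Pi_a$ the projection on the frequencies~$|\xi|\leq a$, we set~$J\eqdefa\Pi_{\ka N}$,
and~$\Lam$ stands both for~$|\xi|+|k|$ and for the corresponding Fourier multiplier.
For~$\s\geq0$ let
\[
|f|_\s\eqdefa\sum_{\xi,k}(1+\Lam)e^{\s\Lam}|\wh f(\xi,k)|.
\]
As~$\Lam$ is subadditive, we have for any first order derivatives~$\partial$
and~$\partial'$ in~$(x,\theta)$
\begin{equation}\label{algebra}
|fh|_\s\leq|f|_\s|h|_\s\andf
|\partial f\,\partial'h|_\s\leq|\Lam f|_\s|h|_\s+|f|_\s|\Lam h|_\s.
\end{equation}
At time~$\tau$ we shall use the radius~$\s(\tau)\eqdefa2-\ka\tau$, which stays
in~$[3/2,2]$ on~$[0,L]$.

Given a function~$\phi(\tau,x)$, we associate with each profile the function
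\[
f^\sharp(\tau,x)\eqdefa f\bigl(\tau,x,K\cdot x+N\phi(\tau,x)\bigr).
\]
If~$g=\nabla\phi$, then
\begin{equation}\label{chain}
\nabla f^\sharp=N(Df)^\sharp\with D\eqdefa(n+g)\dth+N^{-1}\nabla.
\end{equation}
We look for an approximate solution of~(\ref{rescaled}) of the form~$v^\sharp$, whose
phase is transported by~$\mu\ov v$. To compute the pressure we would have to
invert~$D\cdot D$, whose symbol for~$g=0$ vanishes at~$\xi=-kK$. Those frequencies are
exponentially small in an analytic profile, so we remove them from the operator. For a
vector field~$g(x)$, let
\[
Z=Z(g)\eqdefa n+g+N^{-1}\nabla J\dth^{-1}\andf Z^2\eqdefa Z_1^2+Z_2^2+Z_3^2.
\]
The three components of~$Z$ act on oscillating profiles and commute with~$\dth$. On such
profiles we have
\begin{equation}\label{DZ}
D=Z\dth+N^{-1}\nabla(1-J).
\end{equation}
The norm of~$Z_j-n_j$ as an operator for~$|\cdot|_\s$ is at most~$|g|_\s+\ka$. If this
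number is small, it follows that
\begin{equation}\label{Zbounds}
\|Z^2-1\|\leq C(|g|_\s+\ka)\andf\|(Z^2)^{-1}\|\leq2,
\end{equation}
and that~$Z$, $Z^2$ and~$(Z^2)^{-1}$ are Lipschitz functions of~$g$, uniformly in~$\nu$
and~$\s$. Finally let us define
\[
w(v)\eqdefa-\dth^{-1}\dive\wt v\andf
\cQ(v,v')\eqdefa v\cdot\nabla v'+w(v)\dth v'.
\]
The profile system, with unknowns~$v(\tau,x,\theta)$ and~$g(\tau,x)$, is
\[
(PS)\ \left\{
\begin{array}{l}
\partial_\tau\ov v-N^{-2}\Delta\ov v=-\mu\PP\,\ov{\cQ(v,v)}\\[2pt]
\partial_\tau\wt v-\dth^2\wt v=A-Z\pi\\[2pt]
\partial_\tau g=\Gamma\\[2pt]
(v,g)_{|\tau=0}=(v_0,0),
\end{array}\right.
\]
where
\begin{gather*}
\Gamma\eqdefa-\mu\nabla\bigl(\ov v\cdot(n+g)\bigr),\qquad
A\eqdefa(Z^2-1)\dth^2\wt v-\mu\,\wt{\cQ(v,v)},\\
\pi\eqdefa(Z^2)^{-1}\bigl(Z\cdot A+\Gamma\cdot\wt v\bigr).
\end{gather*}
The phase attached to a solution of~$(PS)$ is
\begin{equation}\label{phase}
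\phi(\tau)\eqdefa-\mu\int_0^\tau\ov v\cdot(n+g)\,d\tau',
\end{equation}
and it does satisfy~$\nabla\phi=g$.

\begin{defi}\label{prepared}
{\sl Let~$M\geq1$. A vector valued profile~$v_0$ is~$M$-prepared if~$|v_0|_2\leq M$,
if~$\ov v_0$ is mean free and divergence free, if~$\wt v_0$ only contains frequencies
such that~$|\xi|\leq\ka N$ and~$k=\pm1$, and if~$Z(0)\cdot\wt v_0=0$.}
\end{defi}

The proof rests on three lemmas. The first one solves~$(PS)$, the second one selects the
initial profile, and the third one returns to the Navier-Stokes equations.

\begin{lemma}\label{profile}
{\sl Let~$M\geq1$. There is a constant~$C$ such that for~$\nu$ small enough, one can
associate with each~$M$-prepared~$v_0$ a solution~$(v,g)$ of~$(PS)$ on~$[0,L]$ which
satisfies
\begin{equation}\label{constraints}
\dive\ov v=0,\qquad Z\cdot\wt v=0,\qquad\ov{\cQ(v,v)}=\dive\ov{v\otimes v}
\end{equation}
and, for all~$\tau$ in~$[0,L]$,
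\begin{align}
\label{closelinear}
|g(\tau)|_{\s(\tau)}+\bigl|v(\tau)-e^{\tau N^{-2}\Delta}\ov v_0-e^{-\tau}\wt v_0\bigr|_{\s(\tau)}
&\leq C\ka,\\
\label{decay}
|\wt v(\tau)|_{\s(\tau)}&\leq Ce^{-\frac\tau2}.
\end{align}
The map~$v_0\mapsto v(L)$ is continuous for the norms~$|\cdot|_2$ and~$|\cdot|_{\s(L)}$.}
\end{lemma}

\begin{lemma}\label{choice}
{\sl Let~$U$ and~$V$ be trigonometric fields. There is~$M\geq1$ such that for~$\nu$ small
enough, there is an~$M$-prepared~$v_0$ whose associated solution satisfies
\[
\ov v_0=\mu U\andf\Pi_L\ov v(L)=\mu V.
\]}
\end{lemma}

\begin{lemma}\label{justification}
{\sl Let~$M\geq1$ and let~$m\geq3$ be an integer. If~$\nu$ is small enough and~$v_0$
is~$M$-prepared, then~$v_0(x,K\cdot x)$ is divergence free, the solution~$y$
of~(\ref{rescaled}) with this data is smooth on~$[0,L]$, and
\[
\sup_{\tau\in[0,L]}\|y(\tau)-v^\sharp(\tau)\|_{H^m}\leq e^{-\frac{\ka N}4}.
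\]}
\end{lemma}

\noindent{\bf End of the proof of Theorem~\ref{steering}} Let~$v_0$ be given by
Lemma~\ref{choice}, and define
\[
u_{0,\nu}(x)\eqdefa U(x)+\mu^{-1}\wt v_0(x,K\cdot x)\andf t_\nu\eqdefa\mu^2L.
\]
The spectrum of~$u_{0,\nu}-U$ is within distance~$\ka N$ of~$\pm K$. By~(\ref{sizes})
we have~$t_\nu\leq4L^{-31}$ and~$\|u_{0,\nu}-U\|_{L^\infty}\leq2ML^{16}$, which
is~(\ref{amplitude}). By Lemma~\ref{justification}, $u_{0,\nu}$ is a trigonometric field
and~$u_\nu$ is smooth on~$[0,t_\nu]$. Since~$\s(L)\geq3/2$, Lemmas~\ref{profile}
and~\ref{choice} give
\[
|v(L)-\mu V|_1\leq|\wt v(L)|_1+|(1-\Pi_L)\ov v(L)|_1\leq Ce^{-\frac L2}.
\]
Every derivative of~$g$ is bounded uniformly in~$\nu$ because of~(\ref{closelinear}).
So~(\ref{chain}) and Lemma~\ref{justification} imply that for~$m\geq3$ and small~$\nu$,
\[
\|u_\nu(t_\nu)-V\|_{H^m}\leq C_m\mu^{-1}\bigl(N^me^{-\frac L2}+e^{-\frac{\ka N}4}\bigr).
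\]
As~$e^{-L/2}=\nu^{|\log\nu|/2}$, the right-hand side is smaller than any power of~$\nu$
by~(\ref{sizes}). This proves~(\ref{target}). When~$V=0$, global existence follows
from~(\ref{small}). \hfill$\square$

\subsection{Proof of Lemma~\ref{profile}}
Let~$E$ be the Banach space of profiles whose Fourier coefficients are continuous
on~$[0,L]$ and for which
\[
\|f\|_E\eqdefa\sup_{\tau\in[0,L]}|f(\tau)|_{\s(\tau)}
+\int_0^L\bigl(\ka|\Lam f(\tau)|_{\s(\tau)}+|\dth^2f(\tau)|_{\s(\tau)}\bigr)d\tau
\]
is finite. Source terms are measured
by~$\|h\|_F\eqdefa\int_0^L|h(\tau)|_{\s(\tau)}d\tau$.

Suppose that~$\partial_\tau\wh f+a(\xi,k)\wh f=\wh h$ with~$a(\xi,k)\geq k^2/2$. Then the
function~$Y=e^{\s(\tau)\Lam}|\wh f|$ satisfies
\[
Y'+\Bigl(\ka\Lam+\frac{k^2}2\Bigr)Y\leq e^{\s(\tau)\Lam}|\wh h|.
\]
After integration in time and summation against~$1+\Lam$, we find
\begin{equation}\label{linear}
\|f\|_E\leq3\bigl(|f(0)|_2+\|h\|_F\bigr).
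\end{equation}
This applies to the left-hand sides of~$(PS)$, since~$\ov v$ and~$g$ only contain the
mode~$k=0$.

As for the right-hand sides, (\ref{algebra}) and the bound~$\mu\leq2\ka^2$ give
\begin{equation}\label{bilinear}
\mu\|\cQ(v,v')\|_F\leq C\ka\|v\|_E\|v'\|_E\andf
\|\Gamma\|_F\leq C\ka\|v\|_E(1+\|g\|_E).
\end{equation}
Consider the closed set of pairs~$(v,g)$, with~$g$ independent of~$\theta$, such
that~$\|v\|_E\leq4M$ and~$\|g\|_E\leq\ka^{\frac12}$. From now on the constants may depend
on~$M$. On this set, (\ref{Zbounds}) and~(\ref{bilinear}) yield
\begin{equation}\label{source}
\|\Gamma\|_F\leq C\ka\andf
\mu\bigl\|\PP\,\ov{\cQ(v,v)}\bigr\|_F+\|A-Z\pi\|_F\leq C(\ka+\|g\|_E).
\end{equation}
Let~$(v^+,g^+)$ be obtained by solving the linear equations of~$(PS)$, the right-hand
sides being computed from~$(v,g)$. By~(\ref{linear}) and~(\ref{source}),
\[
\|v^+\|_E\leq3M+C\ka^{\frac12}\andf\|g^+\|_E\leq C\ka,
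\]
so the set is mapped into itself. Let~$\delta$ denote the difference between the
quantities associated with two pairs. The same estimates, together with the Lipschitz
dependence of~$Z$, $Z^2$ and~$(Z^2)^{-1}$ on~$g$, give
\[
\|\delta v^+\|_E\leq C\bigl(\ka^{\frac12}\|\delta v\|_E+\|\delta g\|_E\bigr)\andf
\|\delta g^+\|_E\leq C\ka\bigl(\|\delta v\|_E+\|\delta g\|_E\bigr).
\]
Hence the map is a contraction, of ratio~$C\ka^{\frac12}$, for the
norm~$\|v\|_E+\ka^{-\frac12}\|g\|_E$. Its fixed point solves~$(PS)$ and is a Lipschitz
function of~$v_0$. It satisfies~$\|g\|_E\leq C\ka$, so all the source terms
in~(\ref{source}) are~$O(\ka)$. Since~$e^{\tau\dth^2}\wt v_0=e^{-\tau}\wt v_0$,
Estimate~(\ref{closelinear}) follows from~(\ref{linear}). The equations also show
that~$v$ and~$g$ are~$C^1$ in time for the norm~$|\cdot|_1$.

Let us check~(\ref{constraints}). The first equation of~$(PS)$ preserves the
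condition~$\dive\ov v=0$. Thus~$\dive v+\dth w(v)=0$, so that
\[
\cQ(v,v)=\dive(v\otimes v)+\dth\bigl(w(v)v\bigr),
\]
and the third identity follows. As~$Z$ commutes with~$\dth$ and~$\partial_\tau Z$ is the
multiplication by~$\Gamma$, the definition of~$\pi$ gives
\[
(\partial_\tau-\dth^2)(Z\cdot\wt v)=\Gamma\cdot\wt v+Z\cdot A-Z^2\pi=0.
\]
Since~$Z\cdot\wt v$ vanishes initially, it vanishes for all times.

To prove~(\ref{decay}), we notice that~$\cQ(\ov v,\ov v)$ does not depend on~$\theta$.
So~$\wt{\cQ(v,v)}$ is the oscillating part of~$\cQ(\wt v,v)+\cQ(\ov v,\wt v)$, and every
term of~$A-Z\pi$ has~$\wt v$ as a factor. Setting~$z\eqdefa e^{\frac\tau2}\wt v$, which belongs to~$E$, we deduce
from~(\ref{Zbounds}), (\ref{bilinear}) and the bound on~$g$ that
\[
\Bigl\|\Bigl(\partial_\tau-\dth^2-\frac12\Bigr)z\Bigr\|_F\leq C\ka\|z\|_E.
\]
As~$k^2-1/2\geq k^2/2$ for~$k\neq0$, Estimate~(\ref{linear})
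gives~$\|z\|_E\leq3M+C\ka\|z\|_E$. Hence~$\|z\|_E\leq4M$ and the lemma is proved.
\hfill$\square$

\subsection{Proof of Lemma~\ref{choice}}\label{proofchoice}
To leading order, a wave of direction~$n$ can only produce stresses~$R$ such that~$Rn=0$.
The choice of~$\omega$ ensures that these are enough. Let~$\cH$ be the finite dimensional
space of trigonometric fields with spectrum in~$\{|\xi|\leq L\}$.

\begin{prop}\label{stress}
{\sl If~$\nu$ is small enough, there is a linear map~$\cR$ from~$\cH$ to the space of
fields of real symmetric matrices on~$\T^3$ such that
\[
(\cR f)n=0,\qquad\PP\dive\cR f=f\andf|\cR f|_2\leq C|\Lam^5f|_2.
\]}
\end{prop}

\begin{proof}
Let~$\xi$ be a nonzero element of~$\Z^3$. Then~$\omega\cdot\xi$ is a nonzero algebraic
integer of the cubic field~${\mathbf Q}(2^{\frac13})$. Its product with its two
conjugates is a nonzero integer, and the conjugates are bounded by~$C|\xi|$.
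Therefore~$|\omega\cdot\xi|\geq c|\xi|^{-2}$. Applying this to~$\xi\wedge e$, where~$e$
is a vector of the canonical basis which is not parallel to~$\xi$, we also
get~$|\omega\wedge\xi|\geq c|\xi|^{-2}$. Now~$n$ is at distance~$O(1/N)$
from~$\omega/|\omega|$, and~$L^3/N$ tends to zero with~$\nu$. So,
setting~$\xi'\eqdefa\xi-(\xi\cdot n)n$, we have with a smaller~$c$
\begin{equation}\label{dioph}
|\xi\cdot n|\geq c|\xi|^{-2}\andf|\xi'|\geq c|\xi|^{-2}\quad\hbox{for }0<|\xi|\leq L.
\end{equation}
For those frequencies let us define
\[
a\eqdefa\wh f(\xi)-\frac{\wh f(\xi)\cdot n}{\xi\cdot n}\,\xi\andf
\wh{\cR f}(\xi)\eqdefa-i\,\frac{a\otimes\xi'+\xi'\otimes a}{|\xi'|^2}
+i\,\frac{(a\cdot\xi')\,\xi'\otimes\xi'}{|\xi'|^4},
\]
the other coefficients being zero. This defines a real symmetric field. As~$a\cdot n$
and~$\xi'\cdot n$ vanish, we have~$\wh{\cR f}(\xi)n=0$ and
\[
i\,\wh{\cR f}(\xi)\xi=i\,\wh{\cR f}(\xi)\xi'=a.
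\]
The projection of~$a$ on~$\xi^\perp$ is~$\wh f(\xi)$, so~$\PP\dive\cR f=f$.
Finally~(\ref{dioph}) gives~$|\wh{\cR f}(\xi)|\leq C|\xi|^5|\wh f(\xi)|$.
\end{proof}

For small~$\nu$, the fields~$U$ and~$V$ belong to~$\cH$. Given~$h$ in~$\cH$ such
that~$|h|_2\leq L^{-5}$, let us set
\[
R\eqdefa\cR(U-V+h).
\]
By Proposition~\ref{stress} there is a number~$\rho>0$, depending only on~$U$ and~$V$,
such that~$|R|_2\leq\rho/2$. By~(\ref{algebra}), the binomial series defines a field of
symmetric matrices
\[
S\eqdefa\sqrt\rho\,(\Id+\rho^{-1}R)^{\frac12}\with
|S|_2\leq C,\quad S^2=\rho\Id+R,\quad Sn=\sqrt\rho\,n.
\]
Let~$(e_1,e_2)$ be an orthonormal basis of~$n^\perp$ and
let~$W\eqdefa2S(e_1\cos\theta+e_2\sin\theta)$. Then~$W\cdot n=0$
and~$\ov{W\otimes W}=2\rho(\Id-n\otimes n)+2R$. The first term is constant, hence
\begin{equation}\label{mainstress}
\PP\dive\ov{W\otimes W}=2(U-V+h).
\end{equation}
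Writing~$Z_\circ$ for the Fourier multiplier~$Z(0)$, we define the initial profile by
\[
\ov v_0\eqdefa\mu U\andf
\wt v_0\eqdefa JW-Z_\circ(Z_\circ^2)^{-1}(Z_\circ\cdot JW).
\]
Since~$Z_\circ\cdot JW=(Z_\circ-n)\cdot JW$, we have~$|\wt v_0-JW|_2\leq C\ka$. The
profile~$v_0$ depends continuously on~$h$, and it is~$M$-prepared for some~$M$ depending
only on~$U$ and~$V$.

Let~$(v,g)$ be given by Lemma~\ref{profile}. By~(\ref{closelinear}),
\[
|v(\tau)-e^{-\tau}JW|_{\s(\tau)}\leq C\ka,\quad\hbox{while}\quad
|W-JW|_1\leq Ce^{-\ka N}.
\]
If~$f$ does not depend on~$\theta$ and~$\s\leq2$,
then~$|\Pi_Lf|_2\leq e^{(2-\s)L}|f|_\s$. Using this with~$\s=\s(\tau)$ and with~$\s=1$, we
get from~(\ref{algebra}) that for all~$\tau$ in~$[0,L]$,
\begin{equation}\label{stresserror}
\bigl|\Pi_L\bigl(\ov{v\otimes v}-e^{-2\tau}\ov{W\otimes W}\bigr)\bigr|_2
\leq C\ka e^{\ka L^2}+Ce^{L-\ka N}\leq C\ka.
\end{equation}
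Thus the decrease of the radius of analyticity is not felt at frequencies below~$L$.

Let us now integrate the first equation of~$(PS)$. By~(\ref{constraints}),
\[
\mu^{-1}\Pi_L\ov v(L)=U-\int_0^L\Pi_L\PP\dive\ov{v\otimes v}\,d\tau
+\frac1{\mu N^2}\int_0^L\Delta\Pi_L\ov v\,d\tau.
\]
As~$1/(\mu N^2)=\nu\mu$, the norm~$|\cdot|_2$ of the last term is at most~$C\nu\mu L^3$.
With~(\ref{mainstress}) and~(\ref{stresserror}), we find that
\[
\mu^{-1}\Pi_L\ov v(L)=V-h+\cE(h),
\]
where~$\cE(h)$ belongs to~$\cH$ and
\[
|\cE(h)|_2\leq C\bigl(\ka L^2+e^{-2L}+\nu\mu L^3\bigr)\leq CL^{-6}.
\]
For small~$\nu$, the map~$\cE$ therefore sends the ball~$\{|h|_2\leq L^{-5}\}$ of~$\cH$
into itself, and it is continuous by Lemma~\ref{profile}. Brouwer's theorem provides~$h$
such that~$\cE(h)=h$. For this~$h$ we have~$\Pi_L\ov v(L)=\mu V$, as required.
\hfill$\square$

\subsection{Proof of Lemma~\ref{justification}}
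We start with a standard energy estimate, in which we keep track of the frequency.

\begin{prop}\label{energy}
{\sl Let~$m\geq3$ be an integer and let~$B\geq1$. There is a constant~$C_1$ such that the
following holds for any~$N\geq1$ and any positive~$\mu$, $\eta$ and~$T$. Let~$b$ be a
smooth divergence free vector field on~$[0,T]\times\T^3$ such that
\[
\partial_\tau b+\mu\PP(b\cdot\nabla b)-\eta\Delta b=f\andf
\|\nabla^jb\|_{L^\infty}\leq BN^j\quad\hbox{for }1\leq j\leq m+1.
\]
Let~$y_0$ be smooth and divergence free, and assume that
\[
\delta\eqdefa N^me^{C_1\mu NT}\Bigl(\|y_0-b(0)\|_{H^m}+\int_0^T\|f\|_{H^m}d\tau\Bigr)<1.
\]
Then the solution of~$\partial_\tau y+\mu\PP(y\cdot\nabla y)-\eta\Delta y=0$ with
data~$y_0$ is smooth on~$[0,T]$, and satisfies~$\|y-b\|_{H^m}\leq\delta$ on that interval.}
\end{prop}

\begin{proof}
The difference~$d\eqdefa y-b$ solves
\[
\partial_\tau d+\mu\PP(b\cdot\nabla d+d\cdot\nabla b+d\cdot\nabla d)-\eta\Delta d=-f.
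\]
Let~$Y^2\eqdefa\sum_{|\alpha|\leq m}N^{-2|\alpha|}\|\partial^\alpha d\|_{L^2}^2$, so
that~$Y\leq\|d\|_{H^m}\leq N^mY$. By the Leibniz formula, the~$L^2$ norms
of~$N^{-|\alpha|}[\partial^\alpha,b\cdot\nabla]d$ and
of~$N^{-|\alpha|}\partial^\alpha(d\cdot\nabla b)$ are at most~$CBNY$. By the
Gagliardo-Nirenberg inequalities, that
of~$N^{-|\alpha|}[\partial^\alpha,d\cdot\nabla]d$ is at
most~$C\|\nabla d\|_{L^\infty}Y$. As~$b$ and~$d$ are divergence free, we obtain
\[
Y'\leq C\mu\bigl(BN+\|\nabla d\|_{L^\infty}\bigr)Y+\|f\|_{H^m}.
\]
As long as~$\|d\|_{H^m}\leq1$ we have~$\|\nabla d\|_{L^\infty}\leq C$, and Gronwall's
lemma gives~$\|d\|_{H^m}\leq\delta<1$. A smooth solution can be continued as long as it
remains bounded in~$H^m$, so the result follows by continuity.
\end{proof}

Let us return to the lemma. We say that a profile is \emph{negligible} if for every~$j$ its
norm in~$C^j(\T^3\times\T)$ is at most~$C_je^{-\ka N/2}$, uniformly on~$[0,L]$. We
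write~$f\simeq h$ when~$f-h$ is negligible. Since
\[
|(1-J)f|_{\frac12}\leq e^{-\frac{\ka N}2}|f|_1,
\]
we have~$Jf\simeq f$ whenever~$|f|_1$ is bounded uniformly in~$\tau$ and~$\nu$.
By~(\ref{closelinear}) and the fact that~$\s(\tau)\geq3/2$, this is the case
for~$v$, $g$ and each of their derivatives in~$(x,\theta)$. By~(\ref{Zbounds}) with~$\s=1$, it is also the case
for~$Z_j\dth\wt v$ and for~$\pi$. Moreover~$D$ preserves negligible profiles.
So~(\ref{DZ}) gives
\begin{equation}\label{viscous}
D\cdot Dv\simeq N^{-2}\Delta\ov v+Z^2\dth^2\wt v\andf
D\dth^{-1}\pi\simeq Z\pi.
\end{equation}
Next, the constraint~$Z\cdot\wt v=0$ can be written
\begin{equation}\label{normal}
N(n+g)\cdot\wt v=Jw(v).
\end{equation}
Together with~(\ref{phase}), this removes the factor~$N$ from the transport term:
\begin{align*}
(\partial_\tau+\mu v^\sharp\cdot\nabla)v^\sharp
&=\Bigl(\partial_\tau v+\mu v\cdot\nabla v
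+N\bigl(\partial_\tau\phi+\mu v\cdot(n+g)\bigr)\dth v\Bigr)^\sharp\\
&=\bigl(\partial_\tau v+\mu v\cdot\nabla v+\mu(Jw(v))\dth v\bigr)^\sharp.
\end{align*}
The last profile differs from~$\partial_\tau v+\mu\cQ(v,v)$ by a negligible one. On the
other hand, adding the first two equations of~$(PS)$ we get
\[
\partial_\tau v+\mu\cQ(v,v)-N^{-2}\Delta\ov v-Z^2\dth^2\wt v
=\mu(\Id-\PP)\ov{\cQ(v,v)}-Z\pi.
\]
In view of~(\ref{chain}) and~(\ref{viscous}), there are thus a function~$P$
on~$[0,L]\times\T^3$ and a negligible profile~$f_1$ such that
\begin{equation}\label{approx}
\partial_\tau v^\sharp+\mu v^\sharp\cdot\nabla v^\sharp-N^{-2}\Delta v^\sharp
+\nabla P=f_1^\sharp.
\end{equation}
Using~(\ref{normal}) again, we also have
\[
\dive v^\sharp=\bigl(\dive\wt v+J\dth w(v)\bigr)^\sharp=\bigl((1-J)\dive\wt v\bigr)^\sharp.
\]
This vanishes at~$\tau=0$ because~$J\wt v_0=\wt v_0$, and it comes from a negligible profile
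at all times.

By~(\ref{chain}), if~$f$ is negligible then~$\|f^\sharp\|_{C^j}\leq C_jN^je^{-\ka N/2}$.
Similarly~$\|\nabla^jv^\sharp\|_{L^\infty}\leq C_jN^j$. Let~$b\eqdefa\PP v^\sharp$, so
that~$v^\sharp-b=\nabla\Delta^{-1}\dive v^\sharp$ and~$b(0)=v^\sharp(0)$.
By~(\ref{sizes}), any power of~$N$ is absorbed by a small part of the exponential. Hence,
applying~$\PP$ to~(\ref{approx}), we find that for small~$\nu$ and uniformly on~$[0,L]$,
\[
\|v^\sharp-b\|_{H^{m+3}}
+\bigl\|\partial_\tau b+\mu\PP(b\cdot\nabla b)-N^{-2}\Delta b\bigr\|_{H^m}
\leq e^{-\frac{\ka N}3}.
\]
In particular~$b$ satisfies the bounds of Proposition~\ref{energy}, with a
constant~$B$ independent of~$\nu$. We apply that proposition with~$\eta=N^{-2}$,
$T=L$ and~$y_0=b(0)$. Here
\[
\delta\leq LN^m\exp\Bigl(C_1\mu NL-\frac{\ka N}3\Bigr).
\]
Since~$\mu L\leq2\ka L^{-7}$, we have~$\delta+e^{-\ka N/3}\leq e^{-\ka N/4}$ for
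small~$\nu$. This proves Lemma~\ref{justification}, and with it Theorem~\ref{steering}.
\hfill$\square$

\section{Density and genericity results}\label{proof2}

\subsection{Proof of Theorem~\ref{density}}
If~$U$ is a trigonometric field, we apply Theorem~\ref{steering} with~$V=0$. The spectrum
of~$u_{0,\nu}-U$ meets a bounded number of dyadic blocks, for which~$2^j$ is comparable
to~$N$. Therefore
\begin{equation}\label{rate}
\|u_{0,\nu}-U\|_{B^{-s}_{p,q}}\leq CN^{-s}\|u_{0,\nu}-U\|_{L^\infty}
\leq C\nu^{\frac s2}|\log\nu|^{32}.
\end{equation}
This estimate holds in fact for any choice of~$V$.

For a general~$U$, let~$d_\nu(U)$ be the distance in~$B^{-s}_{p,q}$ from~$U$ to the set of
trigonometric fields which generate a global smooth solution of~$(NS_\nu)$. The
functions~$d_\nu$ are~$1$-Lipschitz, and they tend to zero at every trigonometric field.
Those fields are dense because~$q$ is finite, so~$d_\nu(U)$ tends to zero.
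\hfill$\square$

\subsection{Proof of Theorems~\ref{generic} and~\ref{inviscid}}
We need the continuous dependence on the data near a smooth solution. It is well
known (see for instance~\cite{gip}), and we recall the short argument.

\begin{lemma}\label{stability}
{\sl Let~$X$ be admissible, let~$\nu$ and~$T$ be positive and let~$u$ be a smooth solution
of~$(NS_\nu)$ on~$[0,T]$. If~$u_0'$ is close enough to~$u(0)$ in~$X$, then the
solution~$u'$ with data~$u_0'$ exists on~$[0,T]$. Moreover~$u'(T)$ tends to~$u(T)$ in
every~$H^m$ when~$u_0'$ tends to~$u(0)$ in~$X$.}
\end{lemma}

\begin{proof}
Here the constants may depend on~$\nu$, $T$ and~$u$. The difference~$d\eqdefa u'-u$ must solve
\[
d(t)=e^{\nu t\Delta}d_0-\int_0^te^{\nu(t-t')\Delta}\PP\dive
(u\otimes d+d\otimes u+d\otimes d)(t')\,dt'.
\]
We work in the class~(\ref{katoclass}) on~$]0,T]$, with the
norm~$\sup_te^{-\gamma t}t^{\frac s2}\|d(t)\|_{L^r}$. The first term has norm at
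most~$C\|d_0\|_X$. The operator~$e^{\nu t\Delta}\PP\dive$ has norm at
most~$Ct^{-\frac12}$ on~$L^r$, and at most~$Ct^{-1+\frac s2}$ from~$L^{\frac r2}$
to~$L^r$. Since
\begin{gather*}
\int_0^t(t-t')^{-\frac12}e^{-\gamma(t-t')}t'^{-\frac s2}dt'
\leq C\gamma^{-\frac12}t^{-\frac s2},\\
\int_0^t(t-t')^{-1+\frac s2}t'^{-s}dt'=Ct^{-\frac s2},
\end{gather*}
the linear term has norm at most~$1/2$ for large~$\gamma$, and the bilinear term is
bounded. For small~$d_0$, the contraction principle gives a solution such
that~$t^{\frac s2}\|d(t)\|_{L^r}\leq C\|d_0\|_X$. As~$r>3$, parabolic regularity then
bounds~$u'(T)$ in every Sobolev space, uniformly for small~$d_0$. The convergence follows by
interpolation.
\end{proof}

\subsubsection{Proof of Theorem~\ref{generic}}
Let~$\nu_i\eqdefa1/\lam_i$. For each positive integer~$j$, let~$O_j$ be the union over~$i\geq j$ of
the interiors in~$X$ of the sets~$\cG_{\nu_i}$. We claim that the open set~$O_j$ is dense.
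Let~$U$ be a trigonometric field, and let~$u_{0,\nu}$ be given by Theorem~\ref{steering}
with~$V=0$. For small~$\nu$ we have~$\|u_\nu(t_\nu)\|_{H^{\frac12}}\leq c_0\nu/2$.
By Lemma~\ref{stability} and~(\ref{small}), $u_{0,\nu}$ is then an interior point
of~$\cG_\nu$. So~$u_{0,\nu_i}$ belongs to~$O_j$ for large~$i$, and it tends to~$U$
by~(\ref{rate}). The claim follows, since trigonometric fields are dense in~$X$.

An element~$U$ of the residual set~$\bigcap_jO_j$ belongs to~$\cG_{\nu_i}$ for infinitely
many~$i$. By scaling, $\lam_iU$ belongs to~$\cG_1$ for these indices. \hfill$\square$

\subsubsection{Proof of Theorem~\ref{inviscid}}
Let~$\mathcal D$ be a countable set of trigonometric fields which is dense, for
the~$C^\infty$ topology, among smooth, mean free, divergence free vector fields. For~$V$
in~$\mathcal D$ and~$j\geq1$, consider the set of data in~$X$ with the following property: there
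are~$i\geq j$ and~$t$ in~$]0,1/j]$ such that the solution~$u$ of~$(NS_{\nu_i})$ exists
on~$[0,t]$ and
\[
\|u(t)-V\|_{H^j}<\frac1j\cdotp
\]
Let~$O_{V,j}$ be the interior of that set. By Lemma~\ref{stability}, it contains for large~$i$ the
field~$u_{0,\nu_i}$ which Theorem~\ref{steering} associates with~$V$ and with any given
trigonometric field~$U$. It is therefore dense, by~(\ref{rate}).

Let~$U$ belong to all the sets~$O_{V,j}$, and let~$u_E$ be a smooth, mean free solution of the
Euler equations on~$[0,T]$. We choose a sequence~$(V_j)$ in~$\mathcal D$ converging
to~$u_E(0)$ in~$C^\infty$. Since~$U$ is in~$O_{V_j,j}$, we obtain indices~$i_j\geq j$ and
times~$t_j\leq1/j$ such that the solution~$u_j$ of~$(NS_{\nu_{i_j}})$ with data~$U$
exists on~$[0,t_j]$, and~$u_j(t_j)$ tends to~$u_E(0)$ in every~$H^m$. After an extraction
we may assume that~$(i_j)$ is increasing.

Let us apply Proposition~\ref{energy} with
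\[
N=\mu=1,\quad\eta=\nu_{i_j},\quad b=u_E,\quad f=-\nu_{i_j}\Delta u_E\andf y_0=u_j(t_j).
\]
It shows that~$u_j$ exists on~$[0,T+t_j]$ for large~$j$, and that~$u_j(t_j+\cdot)$ tends
to~$u_E$ in~$C([0,T];H^m)$ for all~$m$. As~$t_j$ tends to zero and~$u_E$ is uniformly
continuous with values in~$H^m$, we conclude that~$u_j$ tends to~$u_E$
in~$C([t_0,T];H^m)$ for every~$t_0$ in~$]0,T[$. \hfill$\square$

\end{document}
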